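\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.3in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\newcommand\PP{\mathbb{P}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\CC{\mathbb{C}}

\title[Roth's theorem for Fuchsian equations]{Roth's theorem with a logarithmic error for Fuchsian differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an irrational power series solving a Fuchsian differential equation agrees with a rational function of degree $n$ to order at most $2n+O(\log n)$. We also show that its diagonal Pad\'e approximants have $O(\log n)$ spurious poles, and that they converge in Stahl's domain outside a set of Hausdorff dimension zero. Under a local condition the logarithms can be removed. The proof combines Stahl's compact set of minimal capacity with a gluing construction for subharmonic functions.
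\end{abstract}

\maketitle

\section{Introduction}

This paper is about the approximation of solutions of linear differential equations by rational functions. For Fuchsian equations we prove the expected bound up to a logarithm. We begin by recalling the problem.

Let $f\in\CC[[t]]$ be irrational, that is, not in $\CC(t)$. Continued fractions provide rational functions $R$ of arbitrarily large degree with $\ord_0(f-R)>2\deg R$. In the opposite direction, Kolchin \cite{Kolchin} proved an analogue of Liouville's inequality for solutions of differential equations, and raised the problem of finding an analogue of Roth's theorem. For linear equations over $\CC(t)$ this was done by Chudnovsky--Chudnovsky \cite{CC} and Osgood \cite{Osgood}: for every $\varepsilon>0$,
\[
\ord_0(f-R)\leq (2+\varepsilon)\deg R+C(f,\varepsilon).
\]
The remaining question is whether one can take $\varepsilon=0$, or equivalently whether the partial quotients of $f$ have bounded degree. For algebraic $f$ this is called the Gonchar--Chudnovsky conjecture; see \cite{AY2}.

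Our main result replaces $\varepsilon\deg R$ by a multiple of $\log\deg R$ for every Fuchsian equation, that is, for every linear equation over $\CC(t)$ whose singular points on $\PP^1$ are all regular.

\begin{thm}\label{thm: intro}
Let $f\in\CC[[t]]$ be an irrational solution of a Fuchsian differential equation. There is a constant $C$ such that every $R\in\CC(t)$ satisfies
\[
\ord_0(f-R)\leq 2\deg R+C\log(2+\deg R).
\]
If $f$ is balanced (Definition \ref{defn: balanced}), then $\ord_0(f-R)\leq 2\deg R+C$.
\end{thm}

The first inequality makes no assumption on the order, the exponents, the monodromy or the position of the singular points. It applies to periods of algebraic families and to all $G$-functions \cite{Andre}. We do not obtain $\varepsilon=0$ for unbalanced $f$, and we do not treat irregular singularities.

To state our second result, put $z=1/t$ and let $\pi_n$ be the $n$-th diagonal Pad\'e approximant of $f$ at $z=\infty$. Stahl attached to $f$ a finite union of arcs $K\subset\CC$ outside which $f$ is single-valued. If $g$ is the Green function of $\PP^1\setminus K$, he proved that $|f-\pi_n|^{1/n}$ tends to $e^{-2g}$ in capacity \cite{Stahl3}. His theorem allows $o(n)$ ``spurious'' poles away from $K$, and it does not give pointwise convergence of the whole sequence.

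\begin{thm}\label{thm: pade}
Let $f$ be as in Theorem \ref{thm: intro}.
\begin{enumerate}
\item In any compact subset of $\CC\setminus K$, the function $\pi_n$ has $O(\log n)$ poles. It has $O(1)$ poles there if $f$ is balanced.
\item For all $z\in\CC\setminus K$ outside a set of Hausdorff dimension zero,
\[
\lim_{n\to\infty}|f(z)-\pi_n(z)|^{1/n}=e^{-2g(z)}.
\]
\end{enumerate}
\end{thm}

The closest earlier work is that of Aptekarev--Yattselev \cite{AY1,AY2}. They prove strong asymptotics for $\pi_n$, and deduce bounds with $O(1)$ in place of our $O(\log n)$, for functions with algebro-logarithmic branch points in general position. In particular, the branch points have to be endpoints of $K$, and exactly three arcs have to meet at every other vertex. Yattselev \cite{Yattselev} allows vertices of any valence for a class of non-vanishing analytic weights. The balanced case of our theorems overlaps with these results. Our main contribution is the unconditional statement, for which we know of no earlier bound of logarithmic size.

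We follow Nuttall \cite{Nuttall} in studying the pair $(q,qf-p)$, where $R=p/q$, through its jump across $K$. Near an arc of $K$ we change to the two continuations of $qf-p$. This is the ``opening of lenses'' in the steepest descent method of Deift--Zhou \cite{DZ}, on which \cite{AY1} is based. The difficulty with that method is that it needs a local model at every vertex of $K$. In general many arcs meet at a singular point of the equation, and the jumps along them are sums of complex powers and logarithms of different sizes.

We avoid local models by working with absolute values only. The logarithms of the various local norms of our pair are nearly subharmonic. We patch them by taking maxima, in the manner of Richberg \cite{Richberg}, and estimate the negative mass which this creates (Theorem \ref{thm: potential}). Both theorems follow from that estimate.

\subsection*{Conventions}
From now on $f$ is as in Theorem \ref{thm: intro}. A formal power series solution at a regular singular point converges, so we regard $f$ as a holomorphic germ at $z=\infty$. We write $S\subset\CC$ for the set of finite singular points of its equation. For a meromorphic germ $\varphi$ at infinity we put $\deg\varphi=-\ord_\infty\varphi$; the degree of the rational function $R$ keeps its usual meaning.

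Constants $C,c>0$ and implied constants may depend on $f$ and on a given compact set, but never on the approximants. Laplacians are taken in the sense of distributions. For functions which may take the value $-\infty$, the notation $u=v+O(A)$ means $v-CA\leq u\leq v+CA$.

\section{Preliminary results}

In this section we first recall Stahl's compact set. We then describe the jumps of $f$ near its vertices. Finally, we record two facts about subharmonic functions.

\subsection{The compact set of minimal capacity}\label{section: stahl}
The germ $f$ can be continued along every path in $\CC\setminus S$. It is not single-valued, since a single-valued solution of a Fuchsian equation is rational. For the same reason no branch of $f$ has an isolated essential singularity. In this situation Stahl's existence and structure theorems read as follows.

\begin{thm}\label{thm: stahl}\cite{Stahl1,Stahl2,Stahl4}
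There is a non-empty finite union of closed analytic arcs $K\subset\CC$, with connected complement $D=\PP^1\setminus K$, having the following properties.
\begin{enumerate}
\item The germ $f$ extends to a meromorphic function on $D$.
\item The continuations of $f$ from the two sides of any arc of $K$ are distinct.
\item If $g$ is the Green function of $D$ with pole at infinity, then $(2\partial g/\partial z)^2$ is the restriction of a rational function $Q$. \qed
\end{enumerate}
\end{thm}

Here $g$ is positive and harmonic on $\CC\setminus K$, tends to zero on $K$, and equals $\log|z|+O(1)$ at infinity. By (3), near any point $a\in K$ we have $g=|\mathrm{Re}\int_a^z\sqrt Q\,dz|$. Hence there are an integer $m\geq1$ and a holomorphic coordinate $\zeta=e^{-s+i\theta}$ centred at $a$ with
\begin{equation}\label{eqn: green}
g=|\mathrm{Im}\,\zeta^{m/2}|=e^{-ms/2}\,|\sin(m\theta/2)|.
\end{equation}
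In this coordinate $K$ is the union of the rays $\theta=\theta_j:=2\pi j/m$.

A \emph{vertex} is a point of $K$ which lies in $S$ or has $m\neq2$. The set $\Sigma$ of vertices is finite, and $K\setminus\Sigma$ is a finite union of open arcs. Label the two sides of each arc $+$ and $-$. Choose disjoint simply connected neighbourhoods of these arcs which avoid $S$ and are sectors near the vertices, and let $U$ be their union. If they are thin enough, the restrictions of $f$ and $g$ to the $\pm$ side extend to a holomorphic function $f_\pm$ and a harmonic function $g_\pm$ on $U$. By \eqref{eqn: green},
\[
g_-=-g_+.
\]
The \emph{jump} $w=f_+-f_-$ does not vanish identically on any component of $U$.

\subsection{The jumps near a vertex}\label{section: jumps}
Fix a vertex $a$. We work on the universal cover of a punctured disc around $a$, with coordinates $(s,\theta)$. Gradients refer to these coordinates, and estimates are uniform for $\theta$ in a bounded interval.

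For $j\in\ZZ$, let $f_j$ be the continuation of $f$ from the sector $S_j=\{\theta_j<\theta<\theta_{j+1}\}$. Up to sign, $w_j=f_j-f_{j-1}$ is the jump across the $j$-th ray. As the equation is regular at $a$, each $f_j$ and each $w_j$ is a finite sum
\begin{equation}\label{eqn: frobenius}
\sum_{\alpha,k}\zeta^\alpha(\log\zeta)^k\varphi_{\alpha,k}(\zeta)
\end{equation}
over distinct pairs $(\alpha,k)\in\CC\times\ZZ_{\geq0}$, with $\varphi_{\alpha,k}$ holomorphic and $\varphi_{\alpha,k}(0)\neq0$. In the sum for $w_j$, let $\gamma_j$ be the least value of $\mathrm{Re}\,\alpha$, and let $k_j$ be the largest $k$ occurring with $\mathrm{Re}\,\alpha=\gamma_j$.

\begin{defn}\label{defn: balanced}
We say that $f$ is \emph{balanced at $a$} if all exponents $\alpha$ occurring in the $f_j$ are real and $(\gamma_j,k_j)$ is independent of $j$. We say that $f$ is \emph{balanced} if it is balanced at every vertex.
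\end{defn}

When the exponents are real, the condition is automatic at an endpoint of $K$. It also holds at any vertex outside $S$ at which no jump vanishes.

\begin{lem}\label{lem: jumps}
There are smooth functions $\lambda_0(s),\ldots,\lambda_{m-1}(s)$ with $\lambda_j'=O(1)$ and $\lambda_j''=O(s^{-2})$, and a number $\delta>0$, such that the functions $b_j=\log|w_j|-\lambda_j$ have the following properties for all large $\sigma$.
\begin{enumerate}
\item The integral of $|b_j|+|\nabla b_j|$ over $\sigma-1\leq s\leq\sigma$ is $O(1)$.
\item The interval $[\sigma-1,\sigma]$ contains an interval $I$ of length $\delta$ such that all the $b_j$ are $O(1)$ for $s\in I$.
\item If $f$ is balanced at $a$, then $|b_j|+|\nabla b_j|=O(s^{-2})$ and $\lambda_i-\lambda_j=O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\lambda_j=-\gamma_js+k_j\log s$. On a fixed open rectangle in the $\tau$-plane consider the functions
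\[
W_{j,\sigma}(\tau)=e^{-\lambda_j(\sigma)}\,w_j(e^{\tau-\sigma}).
\]
By \eqref{eqn: frobenius} they are bounded as $\sigma\to\infty$. Each of their limits has the form $\sum c_\alpha e^{\alpha\tau}$, where the sum is over the terms with $\mathrm{Re}\,\alpha=\gamma_j$ and $k=k_j$, and $|c_\alpha|=|\varphi_{\alpha,k_j}(0)|$. So no limit vanishes identically. By Hurwitz's theorem, on a smaller rectangle $W_{j,\sigma}$ is the product of a bounded number of factors $\tau-\tau_i$, with $\tau_i$ bounded, and of a holomorphic function bounded away from $0$ and $\infty$. This gives (1). Choosing $I$ away from all the $\tau_i$ gives (2).

Suppose that $f$ is balanced at $a$. Then, for some $\delta'>0$,
\[
w_j=\zeta^{\gamma_j}\bigl(P_j(\log\zeta)+O(e^{-\delta' s})\bigr),
\]
where $P_j$ is a polynomial of degree $k_j$. Since $\log\zeta=-s+i\theta$, there are real constants $c_j,c_j'$ with
\[
\log|w_j|=-\gamma_js+k_j\log s+c_j+c_j'/s+O(s^{-2}).
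\]
Add $c_j+c_j'/s$ to $\lambda_j$. Then $b_j=O(s^{-2})$ and $\Delta b_j=-\lambda_j''=O(s^{-2})$, so $\nabla b_j=O(s^{-2})$ by the interior gradient estimate. The last assertion holds because $(\gamma_j,k_j)$ is independent of $j$.
\end{proof}

\begin{lem}\label{lem: laurent}
Suppose that $f$ is balanced at $a$. There is an integer $M$ with the following property. For every large $\sigma$ there is a Laurent polynomial $F(\zeta)$, with a pole of order at most $M$, such that $f-F=O(e^{\lambda_0(\sigma)})$ on the part of the annulus $\sigma-1\leq s\leq\sigma$ outside $K$.
\end{lem}

\begin{proof}
Write $(\gamma,k)$ for the common value of the $(\gamma_j,k_j)$. All the $w_j$ are $O(e^{-\gamma s}s^k)$, so it suffices to approximate $f_0$. Since $f_m(s,\theta+2\pi)=f_0(s,\theta)$, we also have
\[
f_0(s,\theta+2\pi)-f_0(s,\theta)=O(e^{-\gamma s}s^k).
\]
Write $f_0=\sum_{\beta\leq\gamma}\zeta^\beta P_\beta(\log\zeta)+o(e^{-\gamma s})$, where the sum is finite and the $P_\beta$ are polynomials. By the last estimate, the polynomial $e^{2\pi i\beta}P_\beta(X+2\pi i)-P_\beta(X)$ is zero for $\beta<\gamma$ and has degree at most $k$ for $\beta=\gamma$. Hence the terms with $\beta<\gamma$ form a Laurent polynomial $F_0$. If $\gamma\notin\ZZ$, then $P_\gamma$ has degree at most $k$, and we take $F=F_0$. If $\gamma\in\ZZ$, then $P_\gamma$ has degree at most $k+1$, and we take $F=F_0+\zeta^\gamma P_\gamma(-\sigma)$.
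\end{proof}

\subsection{Subharmonic functions}
If $\Delta v_i\geq-\mu_i$ for $i=0,1$, where the $\mu_i$ are positive measures, then $\Delta\max(v_0,v_1)\geq-\mu_0-\mu_1$. To see this, add to both functions a local potential of $\mu_0+\mu_1$. This remark gives the following form of Richberg's patching argument.

\begin{lem}\label{lem: glue}
Let $\Omega\subset\CC$ be open, and let $\chi:\Omega\to[0,1]$ and $\eta:\Omega\to(0,\infty)$ be smooth. Let $v_0$ and $v_1$ be locally integrable on $\{\chi<1\}$ and $\{\chi>0\}$ respectively, with $\Delta v_i\geq-\mu_i$. Suppose that $v_0-\eta\leq v_1\leq v_0+\eta$ on $\{0<\chi<1\}$. Put $\phi=2\eta(2\chi-1)$. Then there is a function $v$ on $\Omega$ which equals $v_0$ on $\{\chi=0\}$, differs from each $v_i$ by at most $3\eta$ on the domain of $v_i$, and satisfies
\[
\Delta v\geq-\mu_0-\mu_1-\mathbf 1_{\{\chi>0\}}|\Delta\phi|.
\]
\end{lem}

\begin{proof}
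Let $v=\max(v_0,v_1+\phi)$ on $\{0<\chi<1\}$. This equals $v_0$ where $\chi<1/4$ and $v_1+\phi$ where $\chi>3/4$. Extend $v$ by these two formulas.
\end{proof}

\begin{lem}\label{lem: compact}
Let $\Omega\subset\CC$ be a domain and let $\Lambda_n\geq1$. Let $v_n=\log|F_n|+H_n$, with $F_n$ holomorphic and $H_n$ harmonic on $\Omega$. Suppose that $\max(v_n,0)/\Lambda_n$ is bounded in $L^1_{\mathrm{loc}}(\Omega)$, and that the supremum of $v_n/\Lambda_n$ over some fixed compact set is bounded below. Then $v_n/\Lambda_n$ is bounded in $L^1_{\mathrm{loc}}(\Omega)$. Moreover, on any compact set $E\subset\Omega$,
\[
v_n(z)=\sum_i\log|z-x_i|+O(\Lambda_n),
\]
where the $x_i$ are the zeros of $F_n$ in a fixed relatively compact neighbourhood of $E$, and their number is $O(\Lambda_n)$.
\end{lem}

\begin{proof}
By the sub-mean inequality, $v_n/\Lambda_n$ is locally uniformly bounded above. No subsequence tends to $-\infty$ locally uniformly. The first claim is therefore the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hormander}. Pairing $\Delta v_n$ with a test function bounds the number of zeros. Finally, $v_n-\sum\log|z-x_i|$ is harmonic near $E$ with $L^1$-norm $O(\Lambda_n)$, so it is $O(\Lambda_n)$ on $E$.
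\end{proof}

\section{The potential of an approximant}

For $N\geq0$, put $\Lambda(N)=1$ if $f$ is balanced, and $\Lambda(N)=\log(N+3)$ otherwise. Let $p$ and $q\neq0$ be polynomials such that
\[
r=qf-p
\]
has no poles in $\CC\setminus K$. As $f$ is irrational, $r\neq0$. On $U$ we write $r_\pm=qf_\pm-p$, so that
\begin{equation}\label{eqn: jump}
r_+-r_-=wq.
\end{equation}
The purpose of this section is to prove the following theorem.

\begin{thm}\label{thm: potential}
There are locally integrable functions $h,h^*$ on $\CC\setminus K$, vanishing near infinity, and a disc $B\Subset U$ centred on $K$, all depending only on $f$, with the following property. For all $p,q$ as above and all sufficiently large real $N$, there is a locally integrable function $u$ on $\CC$ such that:
\begin{enumerate}
\item $\Delta u\geq-\mu$, where $\mu$ is a positive measure of mass $O(\Lambda(N))$ supported in a fixed compact set;
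\item in a neighbourhood of infinity, and on any compact set $E\subset\CC\setminus K$ once $N\geq N(E)$,
\[
u=\max\bigl(\log|r|+Ng+h,\ \log|q|-Ng+h^*\bigr)+O(1);
\]
\item $u=\max\bigl(\log|r_+|+Ng_+,\ \log|r_-|+Ng_-\bigr)+O(1)$ on $B$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix disjoint discs $\{s>s_0\}$ around the vertices, with $s_0$ large. The Laplacian, viewed as a measure, is conformally invariant. We may therefore compute masses in these discs in the coordinates $(s,\theta)$.

\smallskip
\emph{Step 1: weights near a vertex.}
Extend the functions $\lambda_j$ of Lemma \ref{lem: jumps} to all $j\in\ZZ$ by $\lambda_{j+m}=\lambda_j$. We construct functions $h_j(s,\theta)$ satisfying
\begin{equation}\label{eqn: weights}
h_{j-1}+\lambda_j=h_{j+1}+\lambda_{j+1},\qquad h_{j+m}(s,\theta+2\pi)=h_j(s,\theta).
\end{equation}
Define $y_j(s)$ by the recursion $y_{j+1}-y_{j-1}=\lambda_j-\lambda_{j+1}$. As initial values take $y_0=y_1=0$ if $m$ is even, and $y_0=y_m=0$ if $m$ is odd. The difference $d_j=y_{j+m}-y_j$ depends only on the parity of $j$. If $m$ is odd, then all the $d_j$ vanish, because $d_0=0$ and
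\[
d_m=y_{2m}=\sum_{i=1}^{2m}(-1)^{i+1}\lambda_i=0.
\]
In both cases $h_j=y_j-\theta d_j/2\pi$ satisfies \eqref{eqn: weights}. It is a linear combination of the functions $\lambda_i-\lambda_l$ and $\theta(\lambda_i-\lambda_l)$. Hence, for $j$ and $\theta$ bounded,
\begin{equation}\label{eqn: hbounds}
|h_j|\leq C\max_{i,l}|\lambda_i-\lambda_l|,\qquad \Delta h_j=O(s^{-2}).
\end{equation}

On the sector $S_j$ put $h=h_j$ and $h'=h_{j-1}+\lambda_j$. On the part of $U$ around the $j$-th ray put $\lambda=\lambda_j$. There we also put $(h_+,h_-)=(h_j,h_{j-1})$ if $S_j$ is on the $+$ side, and $(h_+,h_-)=(h_{j-1},h_j)$ otherwise. By \eqref{eqn: weights}, these functions are well defined in the punctured disc, and
\begin{equation}\label{eqn: matching}
h=h_\pm\quad\text{and}\quad h'=h_\mp+\lambda\qquad\text{on the $\pm$ side of $K$ in $U$.}
\end{equation}
After shrinking $U$ and the discs, we can extend $\lambda,h_+,h_-$ smoothly to $U$. We can then extend $h,h'$ smoothly to $\CC\setminus K$ so that they vanish near infinity and \eqref{eqn: matching} holds throughout. None of these functions depends on $N$, $p$ or $q$.

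\smallskip
\emph{Step 2: the local potentials.}
Choose smooth functions $\chi,\chi_0:\CC\setminus\Sigma\to[0,1]$ which are supported in $U$ and depend only on $\theta$ in the discs. We require that $\chi_0=1$ near $K\setminus\Sigma$, and that $\chi=1$ on the support of $\chi_0$. Put
\[
b=\log|w|-\lambda,\qquad h^*=h'+\chi b,
\]
and define
\begin{align*}
u_D&=\max\bigl(\log|r|+Ng+h,\ \log|q|-Ng+h^*\bigr)&&\text{on }\CC\setminus K,\\
u_U&=\max\bigl(\log|r_+|+Ng_++h_+,\ \log|r_-|+Ng_-+h_-\bigr)&&\text{on }U.
\end{align*}

We claim that, outside $K$ and wherever $\chi=1$,
\begin{equation}\label{eqn: compare}
u_D-\epsilon\leq u_U\leq u_D+\epsilon,\qquad\text{where }\epsilon=e^{-2Ng+|h_+-h_-|}.
\end{equation}
By symmetry it suffices to check this on the $+$ side, where $g_+=g$ and $g_-=-g$. Put
\[
X=|r|e^{Ng+h_+},\qquad Y=|wq|e^{-Ng+h_-},\qquad Y'=|r-wq|e^{-Ng+h_-}.
\]
By \eqref{eqn: jump} and \eqref{eqn: matching}, we have $e^{u_D}=\max(X,Y)$ and $e^{u_U}=\max(X,Y')$. As $|Y-Y'|\leq\epsilon X$, each of these maxima is at most $1+\epsilon$ times the other. This proves \eqref{eqn: compare}.

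\smallskip
\emph{Step 3: gluing along the arcs.}
Let $A=C_1\Lambda(N)\geq1$. By Lemma \ref{lem: jumps} and \eqref{eqn: hbounds}, we can choose $C_1$ so that $|\lambda_i-\lambda_l|\leq A$ and $|h_j|\leq A$ for $s_0\leq s\leq2\log N$, at every vertex and for the values of $j$ and $\theta$ used above.

Let $T=\{0<\chi_0<1\}$. By \eqref{eqn: green}, there is a constant $c\in(0,1]$ such that on $T$ we have $g\geq ce^{-ms/2}$ inside the discs and $g\geq c$ outside them. For each vertex $a$, define $s_a$ by
\[
cNe^{-ms_a/2}=A.
\]
Then $s_a\leq2\log N$, and $s_a\to\infty$ as $N\to\infty$. Let $\Omega$ be the complement in $\CC$ of the closed discs $\{s\geq s_a\}$, centres included. At a point of $T$ with $s_0\leq s\leq s_a$ we have
\[
2Ng\geq2Ae^{m(s_a-s)/2}\geq2A+(s_a-s),
\]
and therefore $\epsilon\leq e^{s-s_a}$. On the rest of $T\cap\Omega$ we have $\epsilon=O(e^{-2cN})$.

Put $\eta=e^{-s}+e^{s-s_a}$ for $s_0\leq s<s_a$. Extend $\eta$ to $\Omega$ so that, outside the discs, it is bounded away from zero and has bounded $C^2$-norm, uniformly in $N$. For large $N$ we have $\epsilon\leq\eta$ on $T\cap\Omega$. So we may apply Lemma \ref{lem: glue} to $v_0=u_D$ and $v_1=u_U$, with the cut-off $\chi_0$. Let $u_\Omega$ be the resulting function.

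The functions $\log|q|$, $\log|r|$, $\log|r_\pm|$ and $\log|w|$ are subharmonic, and $g$ and $g_\pm$ are harmonic. Hence the negative part of $\Delta u_\Omega$ is at most the sum of the following three densities:
\begin{gather*}
|\Delta h|+|\Delta h'|+\chi\bigl(|\Delta h_+|+|\Delta h_-|+|\Delta\lambda|\bigr),\\
\mathbf 1_{\{\chi_0>0\}}\bigl|\Delta\bigl(2\eta(2\chi_0-1)\bigr)\bigr|,\qquad
2|\nabla\chi||\nabla b|+|\Delta\chi||b|.
\end{gather*}
All three vanish near infinity and have bounded mass outside the discs. Inside the discs, the first is $O(s^{-2})$ and the second is $O(e^{-s}+e^{s-s_a})$, so both have bounded mass. The third has mass $O(\log N)$ by Lemma \ref{lem: jumps}(1). If $f$ is balanced, it has bounded mass by Lemma \ref{lem: jumps}(3). Thus the negative part of $\Delta u_\Omega$ has mass $O(\Lambda(N))$.

\smallskip
\emph{Step 4: filling in the vertices.}
Fix a vertex $a$, and let $I\subset[s_a-1,s_a]$ be the interval of Lemma \ref{lem: jumps}(2). Put $\omega=e^{\lambda_0(s_a)}$. On the annulus $\{s\in I\}$, the functions $Ng$, $h$, $h_\pm$, $b$ and $\eta$ are $O(A)$, while $h^*$ and $\log|w|$ equal $\log\omega+O(A)$. By \eqref{eqn: jump}, $\max(|r_+|,|r_-|)$ and $\max(|r|,|wq|)$ agree up to a factor $2$. It follows that
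\begin{equation}\label{eqn: annulus}
u_\Omega=\log\max(|r|,\omega|q|)+O(A)
\end{equation}
on this annulus, away from $K$. We now compare the right-hand side with a function $u_a$ defined on the whole disc.

If $f$ is not balanced, let $u_a=\log\max(|p|,|q|)$, which is subharmonic. As $s_a\leq2\log N$, on the annulus we have $|f|\leq N^C$ by \eqref{eqn: frobenius}, and also $N^{-C}\leq\omega\leq N^C$. Since $r=qf-p$, we get $u_\Omega=u_a+O(A)$ there.

If $f$ is balanced, take $F$ from Lemma \ref{lem: laurent} with $\sigma=s_a$, and let
\[
u_a=\log\max(|qF-p|,\omega|q|).
\]
Then $\Delta u_a\geq-2\pi M\delta_a$, where $\delta_a$ is the Dirac mass. On the annulus $|r-(qF-p)|\leq C\omega|q|$, so again $u_\Omega=u_a+O(A)$.

In both cases the estimate extends across $K$, because $e^{u_\Omega}$ and $e^{u_a}$ are continuous on the annulus. Apply Lemma \ref{lem: glue} to $v_0=u_\Omega$ and $v_1=u_a$. We take for $\eta$ a constant multiple of $A$, and for the cut-off a function of $s$ which increases from $0$ to $1$ inside $I$. As $I$ has fixed length, this adds a negative mass $O(A)$.

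Doing this at every vertex gives a function $u$ on $\CC$ satisfying (1). Near infinity $u=u_D$. A compact set $E\subset\CC\setminus K$ is unaffected by Step 4 for large $N$, and $\epsilon\leq1$ on $E\cap\{\chi=1\}$. So $u=u_D+O(1)$ on $E$ by \eqref{eqn: compare}, which is (2). Finally, (3) holds for any small disc $B$ centred on $K\setminus\Sigma$ on which $\chi_0=1$.
\end{proof}

\section{Rational approximation: proof of Theorems \ref{thm: intro} and \ref{thm: pade}}

Recall that $\pi_n=p_n/q_n$, where $p_n$ and $q_n\neq0$ are any polynomials of degree at most $n$ with $\deg(q_nf-p_n)\leq-n-1$. The two theorems of the introduction are contained in the following more precise statement.

\begin{thm}\label{thm: main}
Let $f$ be an irrational solution of a Fuchsian equation, holomorphic at infinity, and let $E\subset\CC\setminus K$ be compact.
\begin{enumerate}
\item Every rational function $R$ of degree $n$ satisfies
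\[
\ord_\infty(f-R)\leq2n+O(\Lambda(n)).
\]
\item The polynomial $q_n$ has $O(\Lambda(n))$ zeros in $E$.
\item There are $O(\Lambda(n))$ points $x_{n,i}$ and $y_{n,i}$, lying in a fixed bounded set, such that on $E$
\[
\log|f-\pi_n|=-2ng+\sum_i\log|z-y_{n,i}|-\sum_i\log|z-x_{n,i}|+O(\Lambda(n)).
\]
\item Outside a subset of $\CC\setminus K$ of Hausdorff dimension zero, $|f-\pi_n|^{1/n}$ converges pointwise to $e^{-2g}$.
\end{enumerate}
\end{thm}

\begin{proof}
The poles of $f$ in $\CC\setminus K$ lie in $S$. Fix a polynomial $P\neq0$ such that $Pf$ has no poles in $\CC\setminus K$.

We start with a general observation. Let $u$ and $\mu$ be given by Theorem \ref{thm: potential}, and put
\[
\kappa=\max(\deg r+N,\ \deg q-N),\qquad v(z)=u(z)+\frac1{2\pi}\int\log|z-x|\,d\mu(x).
\]
Then $v$ agrees almost everywhere with a subharmonic function on $\CC$. By Theorem \ref{thm: potential}(2),
\begin{equation}\label{eqn: growth}
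v(z)-\Bigl(\kappa+\frac{\mu(\CC)}{2\pi}\Bigr)\log|z|\quad\text{is bounded near infinity.}
\end{equation}
By the maximum principle, $v$ cannot tend to $-\infty$ at infinity. Hence
\begin{equation}\label{eqn: kappa}
\kappa\geq-C\Lambda(N).
\end{equation}

To prove (1), write $R$ in lowest terms and multiply its numerator and denominator by $P$. This gives $R=p/q$ with $\deg q\leq n+\deg P$, and $r=qf-p$ has no poles in $\CC\setminus K$. Let $\nu=\ord_\infty(f-R)=\deg q-\deg r$. We may assume that $\nu$ is large. Take $N=\nu/2$. Then $\kappa=\deg q-\nu/2$, and \eqref{eqn: kappa} gives
\[
\nu\leq2n+2\deg P+C\Lambda(\nu/2).
\]
This implies first that $\nu=O(n+1)$, and then (1).

For (2) and (3), we may assume that $n$ is large. Take $p=Pp_n$, $q=Pq_n$ and $N=n$, and write $\Lambda=\Lambda(n)$. Now $\kappa\leq\deg P$. Multiplying $p$ and $q$ by a constant, and adding the logarithm of its modulus to $u$, we may assume that the supremum of $v$ on the closed unit disc is $0$. By \eqref{eqn: growth} and the maximum principle, $v\leq C\Lambda\log^+|z|$. Therefore $v/\Lambda$ is bounded in $L^1_{\mathrm{loc}}(\CC)$, by the compactness theorem used in Lemma \ref{lem: compact}. The same then holds for $u/\Lambda$.

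Consider the functions
\[
\alpha=\log|q|-ng,\quad\beta=\log|r|+ng\ \text{ on }\CC\setminus K,\qquad
\beta_\pm=\log|r_\pm|+ng_\pm\ \text{ on }B.
\]
By parts (2) and (3) of Theorem \ref{thm: potential}, their positive parts are $O(\Lambda)$ in $L^1_{\mathrm{loc}}$. In particular, they are at most $C\Lambda$ on compact sets. To apply Lemma \ref{lem: compact} to $\alpha$ and $\beta$, we need a lower bound for each of them at some point of a fixed compact set.

Fix closed discs $B_+,B_-\subset B\setminus K$, on the $+$ side and the $-$ side respectively. The function $\max(\beta_+,\beta_-)$ is $O(\Lambda)$ in $L^1(B)$. So one of $\beta_+,\beta_-$ is at least $-C\Lambda$ at some point of $B_+\cup B_-$. By symmetry, we may restrict to those $n$ for which this holds for $\beta_+$. By Lemma \ref{lem: compact}, $\beta_+$ is then $O(\Lambda)$ in $L^1_{\mathrm{loc}}(B)$. Hence there are points $z_+\in B_+$ and $z_-\in B_-$ at which $\beta_+\geq-C\Lambda$. At $z_+$ we have $\beta=\beta_+\geq-C\Lambda$. At $z_-$ we have $g_+=-g$ and $wq=r_+-r$, so that
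\[
|w|e^{\alpha}\geq e^{\beta_+}-e^{\beta-2ng}\geq e^{-C\Lambda}-e^{C\Lambda-cn}.
\]
As $\Lambda=o(n)$ and $w$ is bounded on $B_-$, this gives $\alpha(z_-)\geq-C\Lambda$.

Thus Lemma \ref{lem: compact} applies to $\alpha$ and $\beta$ on the domain $\CC\setminus K$. Its conclusion for $\alpha$ gives (2). Since $\log|f-\pi_n|=\beta-\alpha-2ng$, we also obtain (3).

Finally, let $Z_n$ be the union of the discs of radius $e^{-\sqrt n}$ around the points $x_{n,i}$ and $y_{n,i}$. By (3), on $E\setminus Z_n$ we have
\[
\log|f-\pi_n|=-2ng+O(\sqrt n\,\Lambda(n)).
\]
For every $d>0$ the series $\sum_n\Lambda(n)e^{-d\sqrt n}$ converges. So the points which lie in infinitely many $Z_n$ form a set of Hausdorff dimension zero. Exhausting $\CC\setminus K$ by countably many compact sets proves (4).
\end{proof}

\begin{rem}
Let $f=[a_0;a_1,a_2,\ldots]$ be the continued fraction of $f$ in $\CC((1/z))$, and let $n_k=\deg a_1+\cdots+\deg a_k$. The $k$-th convergent has degree $n_k$ and agrees with $f$ to order $2n_k+\deg a_{k+1}$. Theorem \ref{thm: main} gives $n_{k+1}-n_k=O(\log(n_k+3))$. Hence $\deg a_k=O(\log k)$, and the degrees of the $a_k$ are bounded if $f$ is balanced.
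\end{rem}

\begin{rem}
The logarithm enters the proof of Theorem \ref{thm: potential} in two places. In Step 3 it comes from non-real exponents, which allow a jump to have zeros at every scale around a vertex. In Step 4 it comes from jumps of different sizes at the same vertex. For periods and $G$-functions the exponents are rational, so only the second loss occurs. We do not know how to avoid it.
\end{rem}

\end{document}
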